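\documentclass[prl,twocolumn]{revtex4}
\usepackage{amsmath}
\usepackage{amsfonts}

\begin{document}
\title{How many gates does element distinctness need?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum search finds two equal entries in a list of length $N$ in $O(N)$
steps. The well known faster algorithms assume that a large memory can be
read at a superposed address in a single step. When every two-qubit gate is
counted instead, the best bound has been $\widetilde O(N^{6/7})$, for
pseudorandom inputs. We show that $O(N^{3/4+\epsilon})$ gates on
$O(N^{1/2+\epsilon})$ qubits suffice, for every input and every
$\epsilon>0$. More generally, for $P\le\sqrt N$ and up to factors
$N^{\epsilon}$, a machine with $P$ qubits that applies \emph{one gate at a
time} finishes as soon as $P$ processors running quantum search in parallel.
\end{abstract}

\maketitle

\section{Background}

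Whether $N$ items are all different can be decided in $O(N)$ steps by a
quantum search over pairs \cite{grover}. Buhrman et al.\ lowered the number
of queries to about $N^{3/4}$ \cite{buhrman}, and Ambainis lowered it to
$O(N^{2/3})$ \cite{ambainis}, which is optimal \cite{AS}. Both algorithms
consult a large table after almost every query.

Grover and Rudolph questioned whether any advantage is left once this table
is paid for. They asked that the problem be studied in terms of total time
and hardware \cite{GR}. Here we give a new algorithm in a model where every
qubit and every elementary operation is counted.

\section{Parallel Search as a Benchmark}

If $P$ processors share out the pairs and search independently, they finish
in time $O(N/\sqrt P)$. The observation of \cite{GR} is that the algorithms
of \cite{buhrman,ambainis}, with $P$ words of memory, take this same time.

Parallel search performs about $N\sqrt P$ operations in all. So do the other
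two algorithms, once each table lookup is written out as about $P$ gates.
Beals et al.\ beat the benchmark in elapsed time, using $P$ communicating
processors for time $\widetilde O(N/P)$ \cite{beals}. (The tilde hides powers
of $\log N$.) Their total work is $\widetilde O(N)$, as for classical
sorting. We ask how far the total work can be reduced.

\section{Quantum Hardware: Gates \& Memory}

As in \cite{GR}, we make no distinction between memory qubits and processing
qubits. An algorithm is a circuit of two-qubit gates and oracle gates
$|x\rangle|y\rangle\mapsto|x\rangle|y\oplus F(x)\rangle$. Each gate costs one
unit and may act on any qubits. Which qubits it acts on is fixed before the
computation begins, so there is no random access memory, quantum or
classical. The circuit may depend on classical random bits. All hash
functions used below are explicit, and their evaluation is included in the
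cost.

\section{The Element Distinctness Problem}

\subsection{Problem description}

We are given an oracle for a function $F$ on $[N]=\{1,\dots,N\}$, with values
of $O(\log N)$ bits. A \emph{colliding pair} consists of two different
indices with the same value. We must decide whether one exists, with error
probability at most $1/3$ for every $F$.

\subsection{Algorithms \& bounds in terms of gate complexity}

Chailloux, Naya-Plasencia and Schrottenloher showed that a table can be
useful without random access \cite{CNS}. They search only among indices whose
values lie in a small class, so that the table is seldom needed. This finds a
collision in a random function from $[N]$ to $[N]$ with
$\widetilde O(N^{2/5})$ gates. Jaques and Schrottenloher combined this idea
with a quantum walk and an outer search over the class. They find a single
special collision of a pseudorandom function with $\widetilde O(N^{6/7})$
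gates \cite{JS}. This is the best earlier gate count for element distinctness
that we know of. We prove the following.

\medskip
\textbf{Theorem: }\emph{For every $\epsilon>0$ and $1\le P\le\sqrt N$,
element distinctness can be decided with $O(PN^{\epsilon})$ qubits and
$O(N^{1+\epsilon}/\sqrt P)$ gates. In particular, $O(N^{3/4+\epsilon})$ gates
suffice.}
\medskip

Omitting logarithms and factors $N^{\epsilon}$, the comparison is:
\begin{center}
\begin{tabular}{lcc}
\hline
 & qubits & gates\\
\hline
Parallel search \cite{GR} & $P$ & $N\sqrt P$\\
Buhrman et al.\ \cite{buhrman} & $N^{1/2}$ & $N^{5/4}$\\
Ambainis \cite{ambainis} & $N^{2/3}$ & $N^{4/3}$\\
Beals et al.\ \cite{beals} & $P$ & $N$\\
Jaques--Schrottenloher \cite{JS} & $N^{2/7}$ & $N^{6/7}$\\
This paper & $N^{1/2}$ & $N^{3/4}$\\
\hline
\end{tabular}
\end{center}

The outer search of \cite{JS} rebuilds its table each time the class changes.
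We use a tree of nested classes, which can change one branch at a time.
Indices enter at the root and move down. The small upper levels are operated
on often, and the large lower levels rarely.

Rare access to large levels, and routing along a hashed path, are ideas from
oblivious RAM \cite{GO,SCSL}. Bounding a quantum walk by a total weight and
the energy of a flow is due to Belovs \cite{belovs}. What is new here is the
walk, its flow, and the hashing lemma that controls its weights.

\section{Three Ingredients}

Fix an integer $L\ge3$. Let $K$ be a sufficiently large power of two, let
$\Lambda$ be the least power of two that is at least $(\log_2K)^2$, and put
\[
r=K^2\Lambda,\qquad N=r^{L+3}.
\]
Padding with distinct dummy values brings $N$ to this form at the cost of a
constant factor. Constants and powers of logarithms in $O$, $\Theta$ and
$\widetilde O$ may depend on $L$. \emph{The exponent in $K^{O(1)}$ never
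depends on $L$.} Our aim is a circuit with $K^{3L/2+O(1)}$ gates.

\subsection{Isolating one pair}

We begin with a standard subsampling step \cite{VV,ambainis}. Keep each index
with probability $\theta$, using a $4$-wise independent hash function, and
give every discarded index its own dummy value. An injective $F$ stays
injective.

Suppose there are $M\ge1$ colliding pairs, and let $\theta$ be the power of
$1/2$ with $1/256<M\theta^2\le1/64$. At most $\sqrt{2M}+1$ indices share a
value. Given that one colliding pair is kept, another is therefore kept with
probability at most $\theta\sqrt{2M}+M\theta^2<1/2$. So exactly one is kept
with probability at least $1/512$.

We try each of the $O(\log N)$ candidates for $\theta$ a constant number of
times. It then suffices to distinguish, with error $O(1/r)$, an injective $F$
from one with exactly one colliding pair.

\subsection{Running tests at different rates}

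The next lemma lets us use expensive reflections less often than cheap ones.
It is an instance of the transducer method of Belovs, Jeffery and Yolcu
\cite{BJY}. We prove it to make clear that no random access is needed.

\medskip
\textbf{Lemma 1: }\emph{Let $\Pi_1,\dots,\Pi_J$ be orthogonal projectors on a
register, let $|s\rangle$ be a basis state, and let $W,R_1,\dots,R_J\ge1$ be
given. Suppose one of the following holds.}

\emph{(a) Some vector $w$ has $\langle s|w\rangle=1$, $\|w\|^2\le W$ and
$\Pi_iw=0$ for $1\le i\le J$.}

\emph{(b) $|s\rangle=\sum_{i=1}^Jv_i$, with $\Pi_iv_i=v_i$ and
$\|v_i\|^2\le R_i$.}

\emph{Put $\Pi_0=|s\rangle\langle s|$ and $R_0=1$. For $0<\delta<1$, let
$T_i$ be the least power of two that is at least $(J+1)\sqrt{WR_i}/\delta$,
and let $T=\max_iT_i$. The cases can be distinguished with error at most
$\delta$, using $O(T_i)$ controlled reflections $1-2\Pi_i$ for each
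$0\le i\le J$, and $T\,\mathrm{poly}(J,\log T)$ other gates.}
\medskip

\emph{Proof.} Put $\alpha_i=(R_i/W)^{1/4}$ and $B_i=T/T_i$. Add a control
register with basis states $|*,t\rangle$ for $0\le t<T$, and $|i,b\rangle$
for $0\le i\le J$, $0\le b<B_i$. Let $U$ be the circuit that does the
following for $t=0,\dots,T-1$.
\begin{enumerate}
\item Within the span of the $J+1$ control states $|i,t\bmod B_i\rangle$,
negate everything orthogonal to $\sum_i\alpha_i|i,t\bmod B_i\rangle$.
\item For each $i\ge1$ such that $B_i$ divides $t+1$, apply $1-2\Pi_i$ if the
control has the form $|i,b\rangle$.
\item If $B_0$ divides $t+1$, negate the mutually orthogonal vectors
\[
\bigl(\alpha_0|*,t'\rangle-|0,t'\bmod B_0\rangle\bigr)|s\rangle
\]
for $t-B_0<t'\le t$, and fix their complement.
\end{enumerate}
Step 1 touches only the control. Step 3 computes a flag for $|s\rangle$, acts
on the control, and uncomputes the flag. This gives the stated cost.

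Consider the vectors
\[
\xi=\frac1{\sqrt T}\sum_t|*,t\rangle|s\rangle,\qquad
\kappa=\frac1{\sqrt T}\sum_{i,b}|i,b\rangle u_i .
\]
In case (a), take $u_i=\alpha_iw$. Every step then fixes $\xi+\kappa$.

In case (b), take $u_0=|s\rangle/\alpha_0$, and $u_i=-v_i/\alpha_i$ for
$i\ge1$. Since $\sum_i\alpha_iu_i=0$, step 1 negates the terms of $\kappa$
that it acts on. After $B_i$ rounds, each term $|i,b\rangle u_i$ has been
negated once. For $i\ge1$, step 2 then restores these terms. For $i=0$, step
3 restores them and negates $B_0$ new terms of $\xi$. Hence
$U(\xi+\kappa)=-\xi+\kappa$.

In both cases $\|u_i\|^2\le\sqrt{WR_i}$, so
$\|\kappa\|^2=\sum_i\|u_i\|^2/T_i\le\delta$. Thus $U\xi$ is within
$2\sqrt\delta$ of $\xi$ in case (a), and of $-\xi$ in case (b). A Hadamard
test on $\xi$ finds the sign with error at most $\delta$. \hfill$\square$

\subsection{Balanced cells}

For $1\le j\le L$ put $n_j=N/r^j$, and call the elements of $[n_j]$ the
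\emph{cells of height $j$}. We place each index $x$ in a cell $h_j(x)$ of
each height.

Let $h_1(x)=g(F(x))$, where $g$ is a $(2L+6)$-wise independent hash function
into $[n_1]$. For $j<L$, identify $[n_j]$ with
$\mathrm{GF}(n_{j+1})\times[r]$. If $h_j(x)=(z,d)$, call $d$ the \emph{digit}
of $x$ at height $j$, and set
\[
h_{j+1}(x)=\pi_{j,d}(z).
\]
Here the $\pi_{j,d}$ are independent, uniformly random, invertible affine
maps of $\mathrm{GF}(n_{j+1})$. All the $h_j(x)$ can be computed with
$K^{O(1)}$ gates. Colliding indices lie in the same cells.

A cell $c$ of height $j\ge2$ splits into the $r$ subcells
$c[d]=(\pi_{j-1,d}^{-1}(c),d)$, $d\in[r]$. Given $X\subseteq[N]$, let
$\sigma(c)$ be $r^{-j}$ times the number of indices of $X$ in a cell $c$ of
height $j$. Given positive numbers $\lambda_2,\dots,\lambda_L$, define
\begin{equation}\label{Z}
Z(c)=(1+\sigma(c))\,G(c),
\end{equation}
where $G(c)=1$ at height 1, and at height $j\ge2$
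\begin{align}
G(c)&=\frac1{K+1}\sum_{a=0}^K\
\sum_{\substack{d_1,\dots,d_a\\ \text{distinct}}}
y_{d_1}\cdots y_{d_a},\label{G}\\
y_d&=\lambda_jZ(c[d]).\nonumber
\end{align}
These will be the total weights of subtrees. The algorithm knows neither
$\sigma$ nor $Z$, and (\ref{G}) can magnify relative errors by a factor of
order $K$ at every height. Averaging over $r$ subcells shrinks fluctuations
by $\sqrt r$, which is why we took $r$ a little larger than $K^2$.

\medskip
\textbf{Lemma 2: }\emph{There are $\lambda_2,\dots,\lambda_L$, depending only
on $K$ and $L$, with the following property. Suppose $|X|\ge N-1$ and $F$ is
injective on $X$. Then with probability $1-O(1/r)$, every cell has
\[
\tfrac12\le\sigma(c)\le\tfrac32,\qquad \tfrac18\le G(c)\le3,
\]
and every cell of height at least 2 has $y_d=\Theta(1/r)$ for all $d$, and
\begin{equation}\label{tuples}
\frac18\le\sum_{\substack{d_1,\dots,d_a\notin D\\ \text{distinct}}}
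y_{d_1}\cdots y_{d_a}\le3
\end{equation}
for all $a\le K$ and all sets $D$ of at most $K$ digits.}
\medskip

\emph{Proof.} For $j<L$, a \emph{column} is the set of $n_{j+1}$ cells of
height $j$ with a given digit. The \emph{statistics} of height $j$ are the
functions $\sigma^aZ^b$ with $0\le a\le L-j$ and $b\in\{0,1\}$. Put
$\eta_j=r/\sqrt{n_{j+1}}$. Since $n_L=r^3$ and $\Lambda$ is large,
\begin{equation}\label{eta}
\eta_j\le1/(4K),\qquad 2K\eta_{j-1}\le\eta_j/2 .
\end{equation}

We prove the lemma by induction on $j$, together with one more claim for
$j<L$: the average of each statistic $\sigma^aZ^b$ over each column is within
a factor $e^{\pm\eta_j}$ of a number $m_j(a,b)$ that does not depend on $F$,
$X$ or the hash functions. We take
\[
\lambda_{j+1}=\frac1{r\,m_j(0,1)} .
\]
To prove this claim for a statistic $f$, we condition on the lower heights
and check that
\begin{enumerate}
\item[(i)] $\mathbb Ef(c)$ is within a factor $e^{\pm\eta_j/2}$ of
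$m_j(a,b)$;
\item[(ii)] $\mathbb Ef(c)=\Theta(1)$ and $\mathbb Ef(c)^2=O(1)$;
\item[(iii)] $\mathrm{Cov}(f(c),f(c'))\le O(1/n_{j+1})$ for $c\ne c'$.
\end{enumerate}
A column average then has variance $O(1/n_{j+1})=O(\eta_j^2/r^2)$.
Chebyshev's inequality and a union bound over the $r$ columns give the claim,
except with probability $O(1/r)$.

\emph{Height 1.} Up to order $2L+6$, the counts $r\sigma(c)$ have the moments
of a multinomial distribution. Their mean is $r|X|/N$, and their central
moment of order $2L+6$ is $O(r^{L+3})$. So $|\sigma(c)-1|>1/2$ has
probability $O(r^{-L-3})$. There are only $r^{L+2}$ cells, so the bound on
$\sigma$ holds for all of them except with probability $O(1/r)$. The same
moments give (ii).

Each statistic is a nonnegative combination of falling factorials
$(r\sigma(c))_i$ with $i\le L$, and for $c\ne c'$
\[
\mathbb E\,(r\sigma(c))_i\,(r\sigma(c'))_{i'}
=(|X|)_{i+i'}/n_1^{i+i'} .
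\]
The covariances are therefore at most zero. Define $m_1(a,b)$ to be the
expectation when $|X|=N$. For $|X|=N-1$ it changes by a factor $1-O(1/N)$,
which gives (i).

\emph{Height $j\ge2$.} Fix the hash functions at lower heights, and assume
the conclusions hold there. The bound on $\sigma(c)$ is inherited, since
$\sigma(c)$ is the average of the $\sigma(c[d])$. At height $j-1$ we have
$1/8\le Z\le8$, so $m_{j-1}(0,1)=\Theta(1)$ and $y_d=\Theta(1/r)$.

For fixed $c$, the subcells $c[d]$ are independent, and each is uniform in
its column. By (\ref{eta}), the sum $Y=\sum_dy_d$ has
$|\mathbb EY-1|\le1/(2K)$. For a sum of $r$ independent terms in $[0,\beta]$,
Hoeffding's bounds \cite{hoeffding} are
\begin{align*}
\Pr[|Y-\mathbb EY|\ge t]&\le2e^{-2t^2/(r\beta^2)},\\
\mathbb Ee^{t(Y-\mathbb EY)}&\le e^{t^2r\beta^2/8}.
\end{align*}
Here $\beta=O(1/r)$. Thus $|Y-1|>1/K$ has probability
$e^{-\Omega(\Lambda)}$, which is smaller than any fixed power of $1/N$.
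Outside this event, removing up to $2K$ digits leaves a sum between $1-2/K$
and $1+1/K$. Summing over $d_1,\dots,d_a$ one at a time gives (\ref{tuples}),
because $(1-2/K)^K\ge1/8$ and $(1+1/K)^K\le3$. The bound on $G$ follows.

It remains to check (i)--(iii) when $j<L$. Expand $f(c)=\sigma(c)^aZ(c)^b$ in
the variables $\sigma(c[d])$ and $Z(c[d])$, using (\ref{Z}) and (\ref{G}).
The coefficients are nonnegative and do not depend on $F$, $X$ or the hash
functions. In any monomial, each $\sigma(c[d])$ has exponent at most $a+1$.
Each $Z(c[d])$ has exponent at most 1, because the digits in (\ref{G}) are
distinct. So a monomial is a product of at most $K+L\le2K$ statistics of
height $j-1$, evaluated at different subcells. Its expectation is a product
of column averages. Define $m_j(a,b)$ by replacing these averages with the
corresponding $m_{j-1}$. The error is a factor $e^{\pm2K\eta_{j-1}}$, and
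(\ref{eta}) gives (i).

For (ii), we already know that $f(c)=\Theta(1)$ with probability $1-o(1)$.
Also $G(c)\le\max(1,Y)^K$, so $f(c)^2=O(1+e^{2K(Y-1)})$. This has expectation
$O(1)$ by the second Hoeffding bound.

For (iii), the pairs $(c[d],c'[d])$ are independent over $d$, and each is a
uniform pair of distinct cells in its column. Each outcome is thus at most
$(1-1/n_j)^{-r}=1+O(1/n_{j+1})$ times as likely as it would be if all $2r$
cells were independent. Since $f\ge0$, (iii) follows. \hfill$\square$

\section{The Algorithm}

\subsection{A tree of registers}

There are $r^3$ cells of height $L$, and we examine them one by one. Fix one,
$c_*$. Take a complete $K$-ary tree, with its root at height $L$ and its
leaves at height 1. Every node has a \emph{slot}, which is empty or holds an
index. Every node except the root also has a \emph{label}, which is blank or
a digit. The root and the nodes with nonblank labels are \emph{present}.

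The root has cell $c_*$. A child with label $d$ of a node with cell $c$ has
cell $c[d]$. A configuration $\gamma$ of the registers is \emph{valid} if
\begin{itemize}
\item parents of present nodes are present, and present siblings have
different labels;
\item absent nodes have empty slots;
\item an index held by a node other than the root lies in that node's cell.
\end{itemize}
The root may hold any index. For $A\subseteq[K]$ put
\[
p(A)=\frac{|A|!\,(K-|A|)!}{(K+1)!},
\]
so that the sets of each size have total mass $1/(K+1)$. The \emph{weight}
$\omega(\gamma)$ of a valid configuration is a product over the present
nodes. A node of height $j$ contributes
\begin{itemize}
\item a factor $r^{-j}$ if its slot is full, except that this factor is $1/N$
at the root;
\item a factor $p(A)\lambda_j^{|A|}$ if $j\ge2$, where $A$ is the set of
positions of its present children.
\end{itemize}
By (\ref{Z}) and (\ref{G}), the fillings of the subtree of a non-root node
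with cell $c$, using indices from $X$, have total weight $Z(c)$.

Let $s$ be the configuration with all labels blank and all slots empty. Its
weight is $1/(K+1)$.

\subsection{Moves \& tests}

There are three kinds of reversible move. In the last two, $u$ is a given
child of a given node $v$ of height $j$.

\emph{Load:} put any index into the empty root slot, or remove it.

\emph{Pass:} transfer an index $x$ from the slot of $v$ to the empty slot of
$u$, or the reverse. This is allowed when $x$ lies in $c_*$ and its digit at
height $j-1$ is the label of $u$.

\emph{Grow:} change the label of $u$ from blank to a digit not used by its
siblings, or the reverse. This is allowed when $v$ is present and $u$ has an
empty slot and no present child.

Moves preserve validity. Each move $\mu$ partitions the basis states into
blocks of states that it connects, and a state to which it does not apply is
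a block by itself. The weight ratios within a block are known. They are $1/N$
for a load, and $r$ for a pass ($r^4$ from the root). For growing child $k$
beside the children $A$, the ratio is $\lambda_jp(A\cup\{k\})/p(A)$, times
$p(\emptyset)$ if $u$ is not a leaf. We use the same ratios on invalid
states. Let $Q_\mu$ project onto the orthogonal complement of all the vectors
\[
\sum_{\gamma\in\text{block}}\sqrt{\omega(\gamma)}\,|\gamma\rangle .
\]

The value of $Q_\mu$ can be recorded coherently in an ancilla with $K^{O(1)}$
gates. Indeed, a pass or grow move involves only $O(K)$ registers, and its
blocks have at most $r+1$ states. We reversibly separate the name of the
block from the position within it, undo the preparation of the block vector,
compare with zero, and reverse these steps. For the load, the block vector is
an equal superposition of the empty slot and the uniform state on $[N]$.

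For each $2\le j\le L$ and $k\in[K]$, collect the pass moves between all
nodes of height $j$ and their $k$th children. These involve disjoint
registers, so
\[
\Pi=1-\prod_\mu(1-Q_\mu)
\]
is a projector whose range contains that of each $Q_\mu$. Collect the grow
moves in the same way. Call these projectors \emph{tests of height $j$}. The
load by itself is a test of height $L$.

One \emph{final test}, to which we assign height 2, projects onto the states
in which some leaf and its parent hold a colliding pair. There are $J=O(K)$
tests in all. By computing and uncomputing an OR, the controlled reflection
for a test of height $j$ takes
\begin{equation}\label{cost}
K^{L-j+O(1)}\ \text{gates}.
\end{equation}
The algorithm is Lemma 1 applied to these tests and to $|s\rangle$. We now
verify its two cases.

\subsection{When the elements are distinct}

Apply Lemma 2 with $X=[N]$. The valid configurations have total weight
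$2G(c_*)\le6$. Every $Q_\mu$ annihilates
\[
w=\sqrt{K+1}\sum_{\gamma\text{ valid}}\sqrt{\omega(\gamma)}\,|\gamma\rangle ,
\]
and the final test is the zero projector. So case (a) holds with $W=6(K+1)$,
for every $c_*$.

\subsection{When one pair collides}

\textbf{Lemma 3: }\emph{Let $x_1,x_2$ be the only colliding pair, and let it
lie in $c_*$. Suppose the conclusions of Lemma 2 hold for
$X=[N]\setminus\{x_2\}$. Then case (b) holds, with $R_i=K^{L+2j+O(1)}$ for a
test of height $j$.}
\medskip

The proof occupies the rest of this subsection. We construct a random
sequence of moves from $s$ to a state that passes the final test. The
sequence depends on $F$ and is used only in the analysis.

\subsubsection{A random path}

To \emph{deliver} $x$ to a node is to load $x$ and pass it down to that node.
A \emph{plan} for a non-leaf node with cell $c$ is a sequence
$(k_1,d_1),\dots,(k_a,d_a)$ of distinct positions and distinct digits, with
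$0\le a\le K$. We give it probability
\begin{equation}\label{plan}
\frac{(K-a)!}{(K+1)!\,G(c)}\;y_{d_1}\cdots y_{d_a}.
\end{equation}
These probabilities sum to 1 by (\ref{G}). We use two procedures.

\emph{Build$(v)$.} If $v$ is not a leaf, draw a plan. For $i=1,\dots,a$ in
turn, grow child $k_i$ with label $d_i$ and Build it. Finally, whether or not
$v$ is a leaf, with probability $\sigma(c)/(1+\sigma(c))$ deliver to $v$ a
uniformly random index of $X$ in its cell $c$.

\emph{Descend$(v)$.} If $v$ is a leaf, deliver $x_1$ to $v$, deliver $x_2$ to
its parent, and stop. Otherwise let $c[d_*]$ be the subcell containing $x_1$.
Draw a plan conditioned on $a\ge1$ and $d_a=d_*$. Grow and Build its first
$a-1$ children in turn. Then grow the last child and Descend there.

The path is Descend(root), started from $s$. Whenever a delivery begins, the
slots along its route are empty, so all the moves are allowed. By induction,
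Build produces each filling $\gamma$ of its subtree, with indices in $X$,
with probability exactly $\omega(\gamma)/Z(c)$. Each node is called at most
once, and the call is Descend precisely when its cell contains $x_1$.

For a nonnegative measure $\nu$ on valid configurations, write
\[
\hat\nu=\sum_\gamma\frac{\nu(\gamma)}{\sqrt{\omega(\gamma)}}|\gamma\rangle ,
\]
and call $\|\hat\nu\|^2=\sum_\gamma\nu(\gamma)^2/\omega(\gamma)$ its
\emph{energy}. For a move $\mu$, let $\Phi_\mu$ be the expected sum of
\[
\frac{|\gamma\rangle}{\sqrt{\omega(\gamma)}}
-\frac{|\gamma'\rangle}{\sqrt{\omega(\gamma')}}
\]
over the steps $\gamma\to\gamma'$ of the path that use $\mu$. Each term lies
in the range of $Q_\mu$. If $\nu_{\rm end}$ is the distribution of the last
configuration, the sum over all steps telescopes to
\begin{equation}\label{tele}
\sqrt{K+1}\,|s\rangle=\sum_\mu\Phi_\mu+\hat\nu_{\rm end}.
\end{equation}
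The last vector lies in the range of the final test. Grouping the other terms
by test gives a decomposition as in case (b). We must bound its norms.

\subsubsection{The path is well spread}

The \emph{surroundings} $S$ of a node $v$ are the contents of all registers
other than the slot of $v$ and the registers of its proper descendants. Let
$\omega(S)$ be the product of the weight factors of the present nodes outside
the subtree of $v$. Let $\nu_v(S)$ be the probability that $v$ is called with
surroundings $S$, and put
\[
e_v=\sum_S\nu_v(S)^2/\omega(S).
\]
We claim that
\begin{equation}\label{spread}
\sum_{v\text{ of height }j}e_v=\widetilde O(K^{L-j}).
\end{equation}

Consider a call at a non-leaf node $v$, with height $j$ and cell $c$. Let
$q(A,d,k)$ be the probability that it grows child $k$, and that just
afterwards the present children are $A$, with labels $d=(d_i)_{i\in A}$.
Write $a=|A|$ and $y^d=\prod_{i\in A}y_{d_i}$. Then
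\begin{equation}\label{q}
q(A,d,k)=O(\rho/a)\,p(A)\,y^d,
\end{equation}
where $\rho=r$ if the call is Descend and $d_k=d_*$, and $\rho=K$ otherwise.

To see this, fix one of the $(a-1)!$ orderings of $A$ that end in $k$, and a
length $a'\ge a$. The positions can be continued in $(K-a)!/(K-a')!$ ways,
and the sum over the remaining digits is bounded by (\ref{tuples}). By
(\ref{plan}), an unconditioned plan therefore has this beginning and this
length with probability $O(p(A)y^d/a!)$. Summing over orderings and lengths
gives (\ref{q}) for Build.

For Descend, the conditioning event has probability $\Theta(1/r)$, by
(\ref{tuples}) with $D=\{d_*\}$. If $d_*$ is not among the labels $d$,
requiring the plan to end in $d_*$ contributes a factor $O(1/r)$, which
cancels the conditioning. If $d_k=d_*$, only $a'=a$ contributes, and
conditioning costs $O(r)$. In the remaining case $q=0$. This proves
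(\ref{q}).

The sum of $y^d$ over all labellings of $A$ is $O(1)$. Over those with
$d_k=d_*$ it is $O(1/r)$. Hence
\begin{equation}\label{local}
\sum_{A,d,k}\frac{q(A,d,k)^2}{p(A)y^d}
=O\Bigl(\sum_{a=1}^K\frac{K^2+r}{(K+1)a}\Bigr)=\widetilde O(K).
\end{equation}

Now let $u$ be child $k$ of $v$. When $u$ is called, its surroundings $S'$
consist of $S$, the empty slot of $v$, the data $A$ and $d$, and the finished
subtrees $\gamma_i$ for $i\in A\setminus\{k\}$. We have
\begin{align}
\nu_u(S')&=\nu_v(S)\,q(A,d,k)
\prod_{i\ne k}\frac{\omega(\gamma_i)}{Z(c[d_i])},\label{rec}\\
\omega(S')&=\omega(S)\,p(A)\lambda_j^a
\prod_{i\ne k}\omega(\gamma_i).\label{rec2}
\end{align}
Summing $\nu_u(S')^2/\omega(S')$ over the $\gamma_i$ gives
\[
\frac{\nu_v(S)^2}{\omega(S)}\cdot
\frac{q(A,d,k)^2\,Z(c[d_k])}{p(A)y^d}.
\]
Since $Z=O(1)$, (\ref{local}) shows that $\sum_ue_u=\widetilde O(K)\,e_v$,
where $u$ runs over the children of $v$. As $e_{\rm root}=1$, this proves
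(\ref{spread}).

\subsubsection{The energy of one move}

A node $u$ is grown at most once, just before it is called. The measure on
configurations just after this step has energy at most $(K+1)e_u$. Undoing
the step merges at most $r$ configurations into one. It does not decrease
their weight, because $\lambda_j=\Theta(1/r)$ and $p(A\cup\{k\})/p(A)\le K$.
By Cauchy--Schwarz, it multiplies the energy by at most $r$. So for this move
\begin{equation}\label{growbound}
\|\Phi_\mu\|^2\le K^{O(1)}e_u .
\end{equation}

Next consider the delivery that ends Build$(v)$, where $v$ has height $i$ and
cell $c$. It occurs with surroundings $S$, subtree filling $\gamma$ and index
$x$ with probability
\[
\nu_v(S)\,\omega(\gamma)\,r^{-i}/Z(c).
\]
Here the slot of $v$ is empty in $\gamma$. Such fillings have total weight
$G(c)=O(1)$, and there are $O(r^i)$ choices of $x$. While $x$ sits at height
$j$ on its route, the configuration has weight at least
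$\omega(S)\omega(\gamma)r^{-j-3}$. The measure at this stage therefore has
energy $O(r^{j+3}e_v)$.

For the two deliveries made by Descend at a leaf $v$, the probability is at
most $\nu_v(S)$ and the weight is at least $\omega(S)r^{-j-4}$. Each stage
then has energy at most $r^{j+4}e_v$.

Fix the slot occupied by the travelling index, the height $i$ of the calling
node, and which of these three kinds of delivery is being made. The measures
for different calling nodes $v$ have disjoint supports, since $v$ is the only
present node of height $i$ whose cell contains that index. Their energies
therefore add. A pass involves two slots, at most $L$ heights $i$, and three
kinds of delivery. So for the pass from a node of height $j$ to its child
$u$,
\begin{equation}\label{passbound}
\|\Phi_\mu\|^2=O(r^{j+4})\sum_{v\text{ in the subtree of }u}e_v .
\end{equation}

The same reasoning, with $j=L$ and all $v$, bounds the energy just after the
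load. Undoing the load merges at most $N$ configurations into one of $N$
times their weight, so it does not increase the energy. By (\ref{spread}),
the load has $\|\Phi_\mu\|^2\le K^{3L+O(1)}$. Finally, $\nu_{\rm end}$ is the
stage $j=2$ of the delivery of $x_2$, so its energy is at most $K^{L+O(1)}$.

\subsubsection{Moves in one test are orthogonal}

Let $\mu\ne\mu'$ belong to the same test, and let $v\ne v'$ be their parent
nodes. Whenever $\mu$ is used, the call at $v$ is in progress, and the
surroundings of $v$ are as they were when that call began. Thus
\[
\Phi_\mu=\sum_S\frac{\nu_v(S)}{\sqrt{\omega(S)}}\,|S\rangle\otimes\phi_S ,
\]
where $\phi_S$ depends only on the cell of $v$.

Apply (\ref{rec}) and (\ref{rec2}) along the branch from the root to $v$. The
coefficient of $|S\rangle\otimes\phi_S$ is a function of the labels of the
nodes on this branch and their siblings, multiplied by
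$\sqrt{\omega(\gamma)}$ for each finished subtree $\gamma$ hanging off the
branch. Each such $\gamma$ ranges over all fillings with indices in $X$.

The node $v'$ has the same height as $v$. So it is either absent, in which
case $\mu'$ does not apply, or it lies in one of these finished subtrees. In
the second case $\mu'$ changes only the filling of that subtree, and
introduces no new index. On every block of $\mu'$, then, the amplitudes of
$\Phi_\mu$ are proportional to $\sqrt\omega$. This means that
$Q_{\mu'}\Phi_\mu=0$. Since $Q_{\mu'}\Phi_{\mu'}=\Phi_{\mu'}$, the two
vectors are orthogonal.

For a pass or grow test of height $j$, (\ref{spread}), (\ref{growbound}) and
(\ref{passbound}) now give
\[
\Bigl\|\sum_\mu\Phi_\mu\Bigr\|^2=\sum_\mu\|\Phi_\mu\|^2\le K^{L+2j+O(1)},
\]
where we used $r^j=\widetilde O(K^{2j})$. The load and the final test were
bounded above. Together with (\ref{tele}), this proves Lemma 3.
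\hfill$\square$

\subsection{Counting the gates}

Run Lemma 1 with $\delta=r^{-4}$ for each of the $r^3$ cells $c_*$. Report a
collision if any run reports case (b). On injective inputs, and on inputs
with one colliding pair, the error is $O(1/r)$ as required.

A test of height $j$ is used $K^{L/2+j+O(1)}$ times. By (\ref{cost}), its
total cost is
\[
K^{L/2+j+O(1)}\cdot K^{L-j+O(1)}=K^{3L/2+O(1)},
\]
whatever its height. The reflections about $|s\rangle$ and the gates on the
control register obey the same bound. The numbers of tests, of cells $c_*$
and of subsampling trials are all $K^{O(1)}$. The circuit uses $K^{L+O(1)}$
qubits.

Since $N\ge K^{2L}$, we have $N^{3/4+O(1/L)}$ gates on $N^{1/2+O(1/L)}$
qubits, with absolute constants in the exponents. Taking $L$ large proves the
theorem for $P=\sqrt N$. The length of the values enters the cost only
polynomially, through hashing and comparison.

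For smaller $P$, cut the domain into $B=O(N/P^2)$ groups of $O(P^2)$ indices.
Any colliding pair lies in the union of two groups. We test such a union with
the circuit above, taking the majority of $O(\log N)$ independent copies. By
Markov's inequality and a union bound, most choices of the random bits give a
test with error at most $N^{-4}$ on all $B^2$ unions at once. Quantum search
over the unions makes $O(B)$ coherent calls to this test. The total is
$O(BP^{3/2}N^{\epsilon})=O(N^{1+\epsilon}/\sqrt P)$ gates on
$O(PN^{\epsilon})$ qubits. This completes the proof of the theorem.

\subsection{Related problems}

A colliding pair can be \emph{found} at the same cost, up to logarithms.
Split the domain into thirds, keep two whose union contains a collision, and
repeat. In particular, a claw between two injective functions can be found
with $O(N^{3/4+\epsilon})$ gates.

The usual birthday reduction \cite{AS} carries the theorem over to the
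problem of telling one-to-one from two-to-one functions. The sample must have
a short description, so we choose it as follows. Arrange the domain in rows
of length $m=\Theta(\sqrt N)$, with $m\ge\sqrt N$ and dummy values as
padding. Take one random row, and one $4$-wise independent random entry from
each row. Test these two sets separately.

Suppose $F$ is two-to-one. If at least half the colliding pairs lie within
rows, the first set contains one with constant probability. Otherwise the
expected number $\tau$ of pairs in the second set satisfies
$\Omega(1)\le\tau\le1/2$, and it contains one with probability at least
$\tau-\tau^2/2$. So $O(N^{3/8+\epsilon})$ gates suffice. This exponent is
below the $2/5$ of \cite{CNS}, although their algorithm needs far fewer
qubits.

\subsection{Optimality of the algorithm?}

We have no matching lower bound. The best bound we know on the number of
gates is the query bound $\Omega(N^{2/3})$.

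More is known when space is limited. For finding a colliding pair with $T$
queries and $P$ qubits, Ding et al.\ prove $T^{5/2}P=\Omega(N^2)$
\cite{ding}. Magniez and Zur prove $T^2P=\Omega(N^2\log N)$ for algorithms
that treat the values of $F$ symmetrically \cite{MZ}. Our algorithm hashes
the values, so their result does not directly apply to it. If their bound
holds for all algorithms, then our gate count is optimal for its number of
qubits, up to factors $N^{O(\epsilon)}$, for every $P\le\sqrt N$.

Our accounting allows long range gates and does not charge for idle qubits.
If every qubit is charged at every time step, the algorithm only ties with
the benchmark of \cite{GR}. Its gain is in the number of operations.

\section{CONCLUSION}

Element distinctness can be solved with $O(N^{3/4+\epsilon})$ elementary
gates, on every input and without random access memory. The time and space
of the algorithm of Buhrman et al.\ are thus essentially attainable with all
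memory operations counted. Parallel search reaches the same time only by
doing about $\sqrt N$ times as much work. Two questions remain.

\textbf{Challenge 1: }\emph{Decide whether $3/4$ is the best exponent for
circuits with any number of qubits. A first step would be a lower bound
polynomially larger than $N^{2/3}$.}

\textbf{Challenge 2: }\emph{Determine how much of the saving survives when
gates may act only between neighbors in a two-dimensional array.}

\end{document}
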